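\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title[Particle limits with rough data]{Particle limits for fractional cross-diffusion systems and Riesz gases with large, rough data}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Global weak solutions to a fractional cross-diffusion system are derived from interacting particles, with or without L\'evy noise. The result holds for all orders of the fractional operators and all initial densities with finite entropy and logarithmic moment. The Riesz kernel $|x|^{-s}$, $d-1<s<d$, may be regularized at a scale as small as $N^{-1/(s+2)}$. For one species, convergence to finite-energy solutions holds for every scale much larger than $N^{-1/s}$, a threshold far below the distance between the particles. With a vanishing thermal noise, no regularization is needed. This gives a mean-field limit from the super-Coulombic Riesz gas to the Caffarelli--V\'azquez equation without any regularity assumption on the limit. The proofs use the Jacobian of the particle flow, a discrete transport inequality, and the instability of flat particle configurations.
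\end{abstract}

\keywords{Cross diffusion, fractional diffusion, Riesz gas, mean-field limit, moderate interaction, weak solutions.}
\subjclass[2020]{35Q70, 35Q92, 35R11, 60K35, 82C22.}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

We derive from interacting particles the fractional cross-diffusion system
\begin{equation}\label{1.eq}
  \pa_t u_i + \sigma_i(-\Delta)^\alpha u_i
  = \diver\bigg(\sum_{j=1}^n a_{ij}u_i\na(-\Delta)^{(\beta-1)/2}u_j\bigg),
  \quad u_i(0)=u_i^0\quad\mbox{in }\R^d,
\end{equation}
for the densities $u_1,\ldots,u_n$ of $n$ populations. Here $d\ge2$, $\sigma_i\ge0$, and $0<\alpha,\beta\le1$. Throughout the paper,
$$
  s=d-1+\beta,\qquad \gamma=\frac{1+\beta}{2}.
$$
If $\beta<1$, the operator $(-\Delta)^{(\beta-1)/2}$ is the convolution with the Riesz kernel $K(x)=c_0|x|^{-s}$, whose gradient is not locally integrable. If $\beta=1$, we put $K=\delta_0$. For $n=1$, $\sigma_1=0$, and $\beta<1$, \eqref{1.eq} is the porous-medium equation with fractional pressure of Caffarelli and V\'azquez \cite{CaVa11}.

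In the particle model, species $i$ consists of $N_i$ individuals of mass $1/(\pi_iN)$, where $\pi_i>0$ is fixed and $N$ is large. Their positions solve
\begin{equation}\label{1.sde}
  dX_i^k = -\sum_{j=1}^n\frac{a_{ij}}{\pi_jN}\sum_{\ell=1}^{N_j}
  \na K_\eps(X_i^k-X_j^\ell)\,dt + dL_i^k,\qquad X_i^k(0)=\xi_i^k .
\end{equation}
The L\'evy process $L_i^k$ has the generator $-\sigma_i(-\Delta)^\alpha$, and $K_\eps=K*\rho_\eps*\rho_\eps$ for a mollifier $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$. The question is whether the empirical measures
$$
  \mu_i^N(t)=\frac{1}{\pi_iN}\sum_{k=1}^{N_i}\delta_{X_i^k(t)}
$$
approach solutions to \eqref{1.eq} when $N\to\infty$ and $\eps=\eps_N\to0$.

Daus, Ptashnyk, and Raithel \cite{DPR22} introduced this model, with $\pi_i=1$, and proved the limit for smooth solutions, hence for short times or small data. They need dominant noise, that is, $\sigma_i>0$ and $2\alpha>1+\beta$, and an interaction range $N^{-a}$ with $a<1/((d+3)(d+4))$. J\"ungel and Zamponi \cite{JuZa22} then showed that, for positive stable matrices in detailed balance, \eqref{1.eq} has global weak solutions for large data, all $\alpha,\beta\in(0,1)$, and all $\sigma_i\ge0$; see \cite{DeZa24} for bounded domains. Their construction does not relate these solutions to the particles. We show that the particles converge to weak solutions in this whole range of data and parameters.

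The method of moderate interaction is due to Oelschl\"ager \cite{Oel85,Oel90}. Local cross-diffusion systems were derived under a logarithmic relation between $\eps$ and $N$ in \cite{CDJ19} for small data and in \cite{CaGu24} for a common pressure; see also \cite{BuEs23} and the quantitative estimates in \cite{LYZ26}. Several species of Brownian particles with at most Newtonian singularities and algebraic scaling are treated in \cite{CGH25}. For the scalar local porous-medium equation, the full moderate regime $N\eps^d\to\infty$ was recently reached in \cite{Full26}, and we claim nothing new in that case.

For one species and singular Riesz kernels, the main tool is the modulated energy of Duerinckx and Serfaty \cite{Due16,Ser20}; see \cite{CRS25} for Brownian particles. In the super-Coulombic range, it needs a limit solution whose velocity is at least Lipschitz continuous. The regularity required by this method is studied in \cite{HRS26,JQWZ26}. Lipschitz continuity already fails for the self-similar solutions, whose profile is $(1-|x|^2)_+^{\gamma}$ \cite{BIK15}. Limits without such an assumption are known in one dimension \cite{BeOn19} and for weaker singularities, for instance for point vortices \cite{Sch96,FHM14} and Brownian Coulomb particles \cite{LLY19}. To our knowledge, none was known for $d\ge2$ and $d-1<s<d$. The difficulty is that the interaction term in the weak formulation is as singular as the energy. One therefore has to show that no energy is stored at microscopic distances.

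Our proofs rest on three observations. First, the divergence of the drift in \eqref{1.sde} is the entropy production of \eqref{1.eq}, evaluated at the mollified empirical measures, minus a diagonal term. Liouville's formula then gives the a priori estimate of \cite{JuZa22} for almost every realization, although the particles have infinite entropy. This is a pathwise relative of the $N$-particle entropy estimate in \cite{FHM14}.

Second, repulsion and noise both increase the maximal correlation between the particles and a fixed uniform distribution. This bounds, at all scales at once, the energy of every cluster that is not close to a hyperplane. The bound is a discrete counterpart of Krylov's estimate \cite{Kry80} and of Serre's compensated integrability \cite{Ser18}. Since $s>d-1$, a cluster that is close to a hyperplane has even more energy at the next smaller scale. So only the smallest scale remains to be controlled.

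Third, a particle whose neighbors lie near a hyperplane through it has an unstable direction. A very weak noise is enough to make such configurations rare.

We set $\psi(x)=\log(1+\sqrt{1+|x|^2})$ and use the following hypotheses.
\begin{enumerate}
\item[(H1)] Parameters: $d\ge2$, $\sigma_i\ge0$, and $\alpha,\beta\in(0,1]$.
\item[(H2)] Interaction matrix: there is $\lambda>0$ with $\sum_{i,j}\pi_ia_{ij}z_iz_j\ge\lambda|z|^2$ for all $z\in\R^n$.
\item[(H3)] Initial densities: $u_i^0\ge0$, $u_i^0(\psi+|\log u_i^0|)\in L^1(\R^d)$, and $m_i:=\int u_i^0dx>0$.
\item[(H4)] Particles: $N_i=\lfloor\pi_im_iN\rfloor$. The $\xi_i^k$ and $L_i^k$, $k\in\mathbb N$, are mutually independent and do not depend on $N$, and $\xi_i^k$ has the density $u_i^0/m_i$. The mollifier $\rho\ge0$ is a radial, radially nonincreasing Schwartz function with $\int\rho\,dx=1$.
\end{enumerate}
The matrices of \cite{JuZa22} satisfy (H2) with their detailed-balance weights $\pi_i$. We need neither symmetry nor a sign of the $a_{ij}$. We say that $\mu^N$ \emph{converges} to $u$ if $\langle\mu_i^N(t),\phi\rangle\to\langle u_i(t),\phi\rangle$ locally uniformly in $t\ge0$ for all $i$ and all $\phi\in C_b(\R^d)$.

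\begin{definition}\label{def.weak}
A \emph{weak solution} to \eqref{1.eq} consists of narrowly continuous curves of densities $u_i(t)\ge0$ of mass $m_i$ such that, for all $T>0$,
$$
  u_i\in L^2(0,T;H^\gamma(\R^d)),\qquad
  u_i(\psi+|\log u_i|)\in L^\infty(0,T;L^1(\R^d)),
$$
and, for all $t>0$ and $\phi\in C_c^\infty(\R^d)$,
\begin{equation}\label{1.weak}
  \langle u_i(t)-u_i^0,\phi\rangle
  +\sigma_i\int_0^t\langle u_i,(-\Delta)^\alpha\phi\rangle d\tau
  =\int_0^t\!\int_{\R^d}u_iv_i\cdot\na\phi\,dxd\tau,
\end{equation}
where $v_i=-\sum_ja_{ij}\na(-\Delta)^{(\beta-1)/2}u_j$.
\end{definition}

\begin{theorem}[Several species]\label{thm.sys}
Assume (H1)--(H4), $\eps_N\to0$, and $\inf_N N\eps_N^{s+2}>0$. Then, almost surely, every subsequence of $(\mu^N)$ has a further subsequence that converges to a weak solution $u$ to \eqref{1.eq}. With $H[u]=\sum_i\pi_i\int u_i\log u_i\,dx$, this solution satisfies, for all $t>0$,
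\begin{equation}\label{1.ei}
  H[u(t)]+\sum_{i=1}^n\int_0^t\Big(4\pi_i\sigma_i\|(-\Delta)^{\alpha/2}\sqrt{u_i}\|_2^2
  +\lambda\|(-\Delta)^{\gamma/2}u_i\|_2^2\Big)d\tau\le H[u^0].
\end{equation}
\end{theorem}

In the plane, for instance, $\eps_N=N^{-1/4}$ is always admissible, while the exponent in \cite{DPR22} is below $1/30$. Theorem \ref{thm.sys} includes the dynamics without noise and the local system $\alpha=\beta=1$ of \cite{CDJ19}.

For one species, we can go much further. We normalize $a_{11}=\pi_1=m_1=1$, drop the index, and write $E[\mu]=\frac12\iint K(x-y)d\mu(x)d\mu(y)$ for the Riesz energy. As in \cite{Sch96}, the nonlinearity is symmetrized.

\begin{definition}
Let $n=1$ and $\beta<1$. A \emph{finite-energy solution} to \eqref{1.eq} is a narrowly continuous curve $\mu(t)$ of probability measures such that $E[\mu(\cdot)]\in L^1_{\rm loc}([0,\infty))$ and, for all $t>0$ and $\phi\in C_c^\infty(\R^d)$,
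\begin{align}\label{1.fe}
  \langle\mu(t)-u^0,\phi\rangle&+\sigma\int_0^t\langle\mu,(-\Delta)^\alpha\phi\rangle d\tau\\
  &=-\frac12\int_0^t\!\iint\na K(x-y)\cdot(\na\phi(x)-\na\phi(y))\,d\mu(x)d\mu(y)d\tau.\nonumber
\end{align}
\end{definition}

\begin{theorem}[Cutoff below the particle distance]\label{thm.cut}
Assume (H1)--(H4), $n=1$, $\beta<1$, $\eps_N\to0$, and $N\eps_N^s\to\infty$. Then, almost surely, every subsequence of $(\mu^N)$ has a further subsequence that converges to a finite-energy solution to \eqref{1.eq}.
\end{theorem}

The scaling condition says only that the largest pair energy $K_\eps(0)/N$ tends to zero. Since $s<d$, it covers the entire moderate regime as well as cutoffs much smaller than the typical particle distance $N^{-1/d}$. Our last result removes the cutoff. It concerns the Riesz gas at temperature $\theta_N$,
\begin{equation}\label{1.gas}
  dX^k=-\frac1N\sum_{\ell\ne k}\na K(X^k-X^\ell)\,dt+\sqrt{2\theta_N}\,dB^k,
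  \qquad X^k(0)=\xi^k,\quad k=1,\ldots,N,
\end{equation}
where the $\xi^k$ are as in (H4) and the $B^k$ are Brownian motions, independent of each other and of the $\xi^k$.

\begin{theorem}[No cutoff]\label{thm.gas}
Let $d\ge2$ and $d-1<s<d$. Let $u^0$ be a probability density satisfying (H3) and $E[u^0]<\infty$. Assume that $\theta_N>0$, $\theta_N\to0$, and $N^{2/s}\theta_N\to\infty$. Then \eqref{1.gas} has a global solution without collisions. Almost surely, every subsequence of its empirical measures has a further subsequence that converges to a finite-energy solution $\mu$ to
$$
  \pa_t\mu=\diver(\mu\na K*\mu),\qquad\mu(0)=u^0,
$$
and $E[\mu(t)]\le E[u^0]$ for all $t>0$.
\end{theorem}

We comment on the scope of these results. First, uniqueness is neither used nor proved. Whenever the solution is unique in its class, the whole sequence converges almost surely. Second, the particle masses are tied to the weights in (H2). If the symmetric part of $(a_{ij})$ is positive definite, we can take $\pi_i=1$, and \eqref{1.sde} has the form used in \cite{DPR22}. In general, it has this form for the rescaled densities $\pi_iu_i$; detailed balance then means that the pair forces obey Newton's third law. Third, we do not know whether the limits in Theorems \ref{thm.cut} and \ref{thm.gas} always satisfy \eqref{1.ei}. Fourth, the case $\theta_N=0$ in \eqref{1.gas} remains open. So does the case of several species with $N\eps^{s+2}\to0$, where the cross terms cannot be symmetrized.

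Section \ref{sec.est} contains the a priori estimates for the particles, and Theorem \ref{thm.sys} is proved in Section \ref{sec.limit}. The short-range energy of one species is estimated in Section \ref{sec.short}. Theorems \ref{thm.cut} and \ref{thm.gas} follow in Section \ref{sec.one}. Some standard tools are placed in the Appendix.

\subsection*{Notation}
We write $\Lambda=(-\Delta)^{1/2}$, $\langle\mu,\phi\rangle=\int\phi\,d\mu$, and $\|\cdot\|_p$ for the norm of $L^p(\R^d)$. The family of cubes $r(z+[0,1)^d)$, $z\in\mathbb Z^d$, is denoted by $\cQ_r$. We fix a countable set $\cD\subset C_c^\infty(\R^d)$ that is dense in $C_0^2(\R^d)$, the space of functions that vanish at infinity together with their first two derivatives. The time $T>0$ is an arbitrary rational number. Constants $c,C>0$ are deterministic. They may depend on $T$, the data, and the test function, but not on $N$. \emph{Eventually} means almost surely for all sufficiently large $N$.

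%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A priori estimates}\label{sec.est}

Let $X=(X_i^k)$, and let $b=(b_i^k)$ be the drift in \eqref{1.sde}. All moments of $\widehat{K_\eps}$ are finite, so $b$ is smooth with bounded derivatives, and \eqref{1.sde} can be solved path by path. It\^o's formula, Lemma \ref{lem.mart} in the Appendix, and the strong law of large numbers show that, almost surely, for all $\phi\in\cD\cup\{\psi\}$,
\begin{equation}\label{2.ito}
  \langle\mu_i^N(t)-u_i^0,\phi\rangle
  +\sigma_i\int_0^t\langle\mu_i^N,(-\Delta)^\alpha\phi\rangle d\tau
  =\int_0^t\Phi_i^N[\phi]\,d\tau+o(1)
\end{equation}
uniformly in $t\le T$. Here $(-\Delta)^\alpha\phi$ is bounded, and
$$
  \Phi_i^N[\phi]=\frac{1}{\pi_iN}\sum_kb_i^k(X)\cdot\na\phi(X_i^k).
$$
We introduce
$$
  w_i=\rho_\eps*\mu_i^N,\qquad D(t)=\sum_{i=1}^n\|\Lambda^\gamma w_i(t)\|_2^2 .
$$

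\begin{lemma}[Jacobian estimate]\label{lem.jac}
Assume (H1)--(H4), and let $\eps=\eps_N>0$ be arbitrary. Then, eventually,
$$
  \int_0^TD\,dt\le C\bigg(1+\sum_{i=1}^n\langle\mu_i^N(T),\psi\rangle+\frac{1}{N\eps^{s+2}}\bigg).
$$
\end{lemma}

\begin{proof}
The term $(j,\ell)=(i,k)$ in $b_i^k$ vanishes identically, so it does not contribute to the divergence. We add and subtract the corresponding diagonal terms. Since $-\Delta K_\eps=\Lambda^\gamma\rho_\eps*\Lambda^\gamma\rho_\eps$ and $d+2\gamma=s+2$, Hypothesis (H2) gives
\begin{equation}\label{2.div}
  \frac1N\diver b(X)=\sum_{i,j}\pi_ia_{ij}\int_{\R^d}\Lambda^\gamma w_i\,\Lambda^\gamma w_j\,dx
  -\sum_i\frac{a_{ii}N_i}{\pi_iN^2}\|\Lambda^\gamma\rho_\eps\|_2^2
  \ge\lambda D-\frac{C}{N\eps^{s+2}}.
\end{equation}

Let $F$ be the density of $X(0)$. Let $g=ce^{-(d+1)\psi}$ be normalized to be a probability density, and put $G(x)=\prod_{i,k}g(x_i^k)$. For a fixed path $L$ of the noise, $Y=X-L$ solves $\dot Y=b(Y+L(t))$. Thus $X(0)\mapsto X(T)$ is a diffeomorphism with Jacobian $\exp\int_0^T\diver b(X)dt$. Conditioning on $L$ and changing variables, we obtain $\EE\,\Xi_N\le\int G\,dx=1$ for
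$$
  \Xi_N=\frac{G(X(T))}{F(X(0))}\exp\int_0^T\diver b(X(t))\,dt .
$$
By Markov's inequality and the Borel--Cantelli lemma, $\Xi_N\le e^N$ eventually. By (H3) and the strong law of large numbers, $N^{-1}\log F(X(0))$ converges almost surely to a finite constant. Finally,
$$
  -N^{-1}\log G(X(T))\le C+C\sum_i\langle\mu_i^N(T),\psi\rangle .
$$
The claim follows by taking the logarithm of $\Xi_N$ and inserting \eqref{2.div}.
\end{proof}

\begin{lemma}[Uniform bounds]\label{lem.unif}
There is $q\in(0,1)$ such that
\begin{equation}\label{2.flux}
  |\Phi_i^N[\phi]|\le C\|\na\phi\|_\infty(1+D)^q .
\end{equation}
Under the assumptions of Theorem \ref{thm.sys}, eventually,
\begin{equation}\label{2.unif}
  \int_0^TD\,dt+\sup_{t\le T}\sum_{i=1}^n\langle\mu_i^N(t),\psi\rangle\le C .
\end{equation}
\end{lemma}

\begin{proof}
Since $\rho$ is even,
\begin{equation}\label{2.Phi}
  \Phi_i^N[\phi]=-\sum_ja_{ij}\int_{\R^d}\big(\rho_\eps*(\mu_i^N\na\phi)\big)\cdot\na\Lambda^{\beta-1}w_j\,dx .
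\end{equation}
The first factor is bounded pointwise by $\|\na\phi\|_\infty w_i$. The masses $\|w_i\|_1$ are bounded and $\beta\le\gamma$. Hence, splitting into low and high frequencies gives
$$
  \|w_i\|_2^2\le C(1+D)^{d/(d+2\gamma)},\qquad\|\Lambda^\beta w_j\|_2^2\le C(1+D).
$$
This proves \eqref{2.flux} with $q=(d+\gamma)/(d+2\gamma)$. Now \eqref{2.ito} with $\phi=\psi$ shows that, eventually,
$$
  \sup_{t\le T}\langle\mu_i^N(t),\psi\rangle\le C+C\bigg(\int_0^TD\,dt\bigg)^q .
$$
We insert this into Lemma \ref{lem.jac} and use $q<1$ to obtain \eqref{2.unif}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Limit for several species}\label{sec.limit}

We prove Theorem \ref{thm.sys}. Fix a realization for which \eqref{2.ito} and \eqref{2.unif} hold for all rational $T$. The rest of the argument is deterministic.

\subsection{Identification of the limit}

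By \eqref{2.flux} and \eqref{2.unif}, $\Phi_i^N[\phi]$ is bounded in $L^{1/q}(0,T)$. Together with \eqref{2.ito}, this verifies the assumptions of Lemma \ref{lem.comp}. Any subsequence therefore has a further subsequence that converges to narrowly continuous curves of measures $u_i(t)$. They have mass $m_i$ and a locally bounded $\psi$-moment.

Along this subsequence, $\widehat{w_i}(t,\xi)\to\widehat{u_i}(t,\xi)$ pointwise and boundedly. By \eqref{2.unif}, the frequencies $|\xi|\ge M$ contribute at most $CM^{-2\gamma}$ to $\int_0^T\|w_i\|_2^2dt$. Consequently,
$$
  w_i\to u_i\quad\mbox{strongly in }L^2(0,T;L^2(\R^d))\mbox{ and weakly in }L^2(0,T;H^\gamma(\R^d)).
$$
In particular, $\na\Lambda^{\beta-1}w_j\rightharpoonup\na\Lambda^{\beta-1}u_j$ weakly in $L^2(0,T;L^2(\R^d))$.

Let $\phi\in\cD$. The function $R_N=\rho_\eps*(\mu_i^N\na\phi)-w_i\na\phi$ satisfies $\|R_N(t)\|_1\le C\eps$ and $|R_N|\le Cw_i$. The majorant converges in $L^2$, so $R_N\to0$ in $L^2(0,T;L^2(\R^d))$ by the generalized dominated convergence theorem. We can thus pass to the limit in \eqref{2.Phi} and \eqref{2.ito}. This gives \eqref{1.weak} for $\phi\in\cD$. Since $u_iv_i\in L^1((0,T)\times\R^d)$, the identity extends to all $\phi\in C_0^2(\R^d)$.

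\subsection{Entropy inequality}

The next lemma completes the proof of Theorem \ref{thm.sys}. It uses a commutator argument in the manner of Constantin, E, and Titi \cite{CET94}, for which $H^\gamma$ is exactly the critical regularity.

\begin{lemma}\label{lem.ent}
Assume (H1)--(H3). Let $u_i(t)$ be narrowly continuous curves of nonnegative measures with mass $m_i$ and bounded $\psi$-moment on $[0,T]$. If $u_i\in L^2(0,T;H^\gamma(\R^d))$ and \eqref{1.weak} holds, then $u_i(t)$ is a density for every $t\le T$, $u_i\log u_i\in L^\infty(0,T;L^1(\R^d))$, and \eqref{1.ei} holds.
\end{lemma}

\begin{proof}
Let $\omega=c(1+|x|^2)^{-(d+2)/2}$ have unit mass, $\omega_r=r^{-d}\omega(\cdot/r)$, and $U_i=\omega_r*u_i$. Then $U_i$ is smooth in $x$, bounded, and positive, and $|\na U_i|\le CU_i/r$. With $g$ as in Lemma \ref{lem.jac}, we have
\begin{equation}\label{3.neg}
  z\log z\ge z\log g-g\qquad\mbox{for }z\ge0 .
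\end{equation}
Hence $U_i(t)\log U_i(t)$ is integrable. The test functions $\omega_r(x-\cdot)\in C_0^2(\R^d)$ give
$$
  \pa_tU_i=-\sigma_i(-\Delta)^\alpha U_i-\diver\big(\omega_r*(u_iv_i)\big)
  \quad\mbox{in }L^1((0,T)\times\R^d).
$$

We multiply by $\pi_i\log(1+U_i/\eta)$, integrate, and let $\eta\to0$. By mass conservation, the time derivative yields the increment of the integral of $U_i\log(U_i+\eta)+\eta\log(1+U_i/\eta)$. Dominated convergence applies to this term and to the flux term. In the diffusion term, we use the double-integral form of the Dirichlet form, Fatou's lemma, and $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$. If $\alpha=1$, we integrate by parts instead. By (H2),
$$
  \sum_i\pi_i\int_{\R^d}\na U_i\cdot(\omega_r*v_i)\,dx\le-\lambda\sum_i\|\Lambda^\gamma U_i\|_2^2 .
$$
With $S_i=\omega_r*(u_iv_i)-U_i\,(\omega_r*v_i)$, we arrive at
\begin{equation}\label{3.eir}
  H[U(t)]+\sum_i\int_0^t\Big(4\pi_i\sigma_i\|\Lambda^\alpha\sqrt{U_i}\|_2^2+\lambda\|\Lambda^\gamma U_i\|_2^2\Big)d\tau
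  \le H[U(0)]+\frac Cr\sum_i\int_0^T\|S_i\|_1d\tau .
\end{equation}

Write $\Delta_hf=f(\cdot+h)-f$. Since $S_i$ is a covariance,
$$
  \|S_i\|_1\le\frac12\iint\omega(y)\omega(z)\|\Delta_{r(y-z)}u_i\|_2\,\|\Delta_{r(y-z)}v_i\|_2\,dydz .
$$
We have $\|\Delta_hu_i\|_2\le C|h|^\gamma\|u_i\|_{H^\gamma}$. Moreover, $v_i\in L^2(0,T;H^{1-\gamma}(\R^d))$, because $\gamma-\beta=1-\gamma$. As $0\le1-\gamma<1$, the quantity $|h|^{\gamma-1}\|\Delta_hv_i\|_2$ is bounded by $C\|v_i\|_{H^{1-\gamma}}$ and tends to zero with $h$ for almost every time. The first moment of $\omega$ is finite. So the last term in \eqref{3.eir} tends to zero as $r\to0$, by dominated convergence.

Jensen's inequality gives $H[U(0)]\le H[u^0]$. For every $t$, we have $U_i(t)\to u_i(t)$ narrowly and $\langle U_i(t),\psi\rangle\to\langle u_i(t),\psi\rangle$. The relative entropy with respect to $g$ is narrowly lower semicontinuous. Therefore, $u_i(t)$ is a density and $H[u(t)]\le\liminf_{r\to0}H[U(t)]$. The dissipation terms are lower semicontinuous as well, because $U_i\to u_i$ and $\sqrt{U_i}\to\sqrt{u_i}$ in $L^2((0,T)\times\R^d)$. This proves \eqref{1.ei}. The bound for $u_i\log u_i$ follows from \eqref{1.ei} and \eqref{3.neg}.
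\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Short-range energy of one species}\label{sec.short}

From now on, $n=1$ and $\beta<1$. We treat \eqref{1.sde} and \eqref{1.gas} together. The latter is the case $\eps=0$, $K_0=K$, $\alpha=1$, $\sigma=\theta_N$. It has no collisions by Lemma \ref{lem.coll}, and \eqref{2.ito} remains valid for it. By Lemma \ref{lem.kernel}, for all $\eps\ge0$,
\begin{equation}\label{4.J}
  -\na K_\eps(x)=J_\eps(x)x,\qquad c(|x|+\eps)^{-s-2}\le J_\eps(x)\le C(|x|+\eps)^{-s-2}.
\end{equation}
We write $X^{k\ell}=X^k-X^\ell$ and $\delta_k=\min_{\ell\ne k}|X^{k\ell}|$, and we set
$$
  \cE^R=\frac{1}{N^2}\sum_{k\ne\ell,\ |X^{k\ell}|\le R}(|X^{k\ell}|+\eps)^{-s},\qquad
  \cE=\cE^\infty,\qquad I_N=\int_0^T\cE\,dt .
$$
Symmetrization gives
\begin{equation}\label{4.Phi}
  \Phi^N[\phi]=\frac{1}{2N^2}\sum_{k\ne\ell}J_\eps(X^{k\ell})X^{k\ell}\cdot\big(\na\phi(X^k)-\na\phi(X^\ell)\big).
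\end{equation}
The pairs with $|X^{k\ell}|\le R$ contribute at most $C\|D^2\phi\|_\infty\cE^R$ to this sum. In particular, \eqref{2.ito} shows that, eventually,
\begin{equation}\label{4.mom}
  \sup_{t\le T}\langle\mu^N(t),\psi\rangle\le C(1+I_N).
\end{equation}

\subsection{A discrete transport inequality}

A \emph{partition} is a family of functions $\chi_1,\ldots,\chi_N\ge0$ on $[0,1]^d$ with $\sum_k\chi_k=1$ and $\int\chi_k\,dy=1/N$. Its barycenters are $y_k=N\int y\chi_k(y)dy$. The vectors $(y_1,\ldots,y_N)$ obtained in this way form a compact convex set $\mathcal Y$, since the set of partitions is convex and weakly* compact. Define
$$
  \cF(z)=\max_{y\in\mathcal Y}\frac1N\sum_{k=1}^Nz_k\cdot y_k,\qquad z\in(\R^d)^N .
$$
This function is convex and Lipschitz continuous. Its subgradients at $z$ are the vectors $y/N$ for which $y$ is a maximizer.

\begin{lemma}\label{lem.ot}
Let $y$ be a maximizer for $z$. For every nonempty $S\subset\{1,\ldots,N\}$, there is a vector $v_S\in\R^d$ with $|v_S|\ge c(d)(|S|/N)^{1/d}$ such that
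\begin{align}
  \sum_{k,\ell\in S}(z_k-z_\ell)\cdot(y_k-y_\ell)&\ge\sum_{k,\ell\in S}|(z_k-z_\ell)\cdot v_S|,\label{4.ota}\\
  (z_k-z_\ell)\cdot(y_k-y_\ell)&\ge|(z_k-z_\ell)\cdot v_{\{k\}}|\qquad\mbox{for all }k,\ell.\label{4.otb}
\end{align}
\end{lemma}

\begin{proof}
Take a partition with barycenters $y$. Put $a=|S|/N$ and $\chi_S=\sum_{k\in S}\chi_k$. Let $Y$ be a random vector with density $\chi_S/a$; its mean is $\bar y=|S|^{-1}\sum_{k\in S}y_k$. The density is at most $1/a$, so $\EE|Y-\bar y|\ge ca^{1/d}$. Hence some coordinate vector $e$ satisfies $\EE|e\cdot(Y-\bar y)|\ge ca^{1/d}$. Let $h_S(Y)$ be one half of the centered version of $\sgn(e\cdot(Y-\bar y))$. Then $|h_S|\le1$ and $\EE h_S(Y)=0$. The vector $v_S=\EE[Yh_S(Y)]$ satisfies $e\cdot v_S=\frac12\EE|e\cdot(Y-\bar y)|$, so it has the required length.

For $k\in S$, put $f_k=|S|^{-1}\sum_{\ell\in S}\sgn((z_k-z_\ell)\cdot v_S)$. Then $|f_k|\le1$ and $\sum_{k\in S}f_k=0$. Replacing $\chi_k$ by $\chi_S(1+f_kh_S)/|S|$ for $k\in S$ gives another partition, whose barycenters for $k\in S$ are $\bar y+f_kv_S$. By maximality,
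$$
  \sum_{k\in S}z_k\cdot(y_k-\bar y)\ge\sum_{k\in S}f_k\,z_k\cdot v_S .
$$
Multiplication by $2|S|$ yields \eqref{4.ota}.

For \eqref{4.otb}, we replace $\chi_k$ by $\frac12(\chi_k+\chi_\ell\pm h_{\{k\}}\chi_k)$ and $\chi_\ell$ by $\frac12(\chi_k+\chi_\ell\mp h_{\{k\}}\chi_k)$. The new barycenters are $\frac12(y_k+y_\ell\pm v_{\{k\}})$ and $\frac12(y_k+y_\ell\mp v_{\{k\}})$. Maximality for both signs gives the claim.
\end{proof}

Let $L\ge2$ be an integer, to be fixed in Lemma \ref{lem.scales}. We call a cube $Q\in\cQ_r$ \emph{thick} at time $t$ if
\begin{equation}\label{4.thick}
  \iint_{Q\times Q}|(x-x')\cdot e|\,d\mu^N(x)d\mu^N(x')\ge\frac{r}{2L}\mu^N(Q)^2
  \qquad\mbox{for all }|e|=1 .
\end{equation}

\begin{lemma}[Dispersion estimate]\label{lem.disp}
There is a process $\Gamma(t)\ge0$ such that $\int_0^T\Gamma\,dt\le C(1+I_N)$ eventually and such that, at every time,
\begin{equation}\label{4.G1}
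  r^{-s-1}\sum_{Q\in\cQ_r\ \mathrm{thick}}\mu^N(Q)^{2+1/d}\le CL\,\Gamma
  \qquad\mbox{for all }r\in(0,1]\mbox{ with }r\ge\eps .
\end{equation}
If $\eps=0$, then also
\begin{equation}\label{4.G2}
  \frac1N\sum_k\tau_k\le CN^{1/d}\,\Gamma,\qquad\mbox{where}\quad
  \tau_k=\min_{|e|=1}\frac1N\sum_{\ell:\,0<|X^{k\ell}|\le1}\frac{|e\cdot X^{k\ell}|}{|X^{k\ell}|^{s+2}} .
\end{equation}
\end{lemma}

\begin{proof}
The particles need not have a first moment, so we fold them into a bounded set. Let $\vartheta$ be a smooth $4$-periodic function on $\R$ that equals the identity on $[0,3]$. For $p\in\{0,1,2,3\}^d$, define
$$
  \Theta_p(x)=\big(\vartheta(x_1-p_1),\ldots,\vartheta(x_d-p_d)\big).
$$
On any axis-parallel cube of side at most $2$, one of these maps is a translation.

Fix $p$ and put $Z^k=\Theta_p(X^k)$. Lemma \ref{lem.conv} provides a Borel choice $y(z)$ of maximizers such that
$$
  \frac1N\sum_k\int_0^Ty_k(Z(t-))\cdot dZ^k(t)\le\cF(Z(T))-\cF(Z(0))\le C .
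$$
We expand $dZ^k$ by It\^o's formula. Since $|y_k|\le\sqrt d$, the martingale part tends to zero by Lemma \ref{lem.mart}, and the part containing $(-\Delta)^\alpha\Theta_p$ is bounded. For the drift, we use $|D\Theta_p(X^k)X^{k\ell}-(Z^k-Z^\ell)|\le C|X^{k\ell}|^2$ and \eqref{4.J}. This gives
$$
  \frac1N\sum_ky_k\cdot D\Theta_p(X^k)b^k\ge\frac12\Gamma_p-C\cE,\qquad
  \Gamma_p:=\frac{1}{N^2}\sum_{k\ne\ell}J_\eps(X^{k\ell})(Z^k-Z^\ell)\cdot(y_k-y_\ell).
$$
Hence $\Gamma=\sum_p\Gamma_p$ satisfies the integral bound.

By \eqref{4.otb}, all terms in $\Gamma_p$ are nonnegative. Given a thick cube $Q$, choose $p$ such that $\Theta_p$ is a translation on $Q$, and let $S$ be the set of particles in $Q$. For $k\ne\ell$ in $S$, we have $J_\eps(X^{k\ell})\ge cr^{-s-2}$. By \eqref{4.ota} and \eqref{4.thick}, these pairs contribute at least $cL^{-1}r^{-s-1}\mu^N(Q)^{2+1/d}$ to $\Gamma_p$. Different cubes involve different pairs, so \eqref{4.G1} follows.

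Given $k$, choose $p$ such that $\Theta_p$ is a translation on the closed unit ball around $X^k$. By \eqref{4.otb}, the terms with first index $k$ contribute at least $cN^{-1-1/d}\tau_k$ to $\Gamma_p$. Summation over $k$ gives \eqref{4.G2}.
\end{proof}

\subsection{Reduction to the smallest scale}

The contribution of the smallest scale is measured by
$$
  \cB=\frac{1}{N\eps^s}+\eps^2D\quad\mbox{if }\eps>0,\qquad
  \cB=\frac{1}{N^2}\sum_k\delta_k^{-s}\quad\mbox{if }\eps=0 .
$$
The next lemma is the place where both inequalities $d-1<s<d$ are needed.

\begin{lemma}\label{lem.scales}
Let $\kappa=(d-s)/(d+1)$. If $L$ is large enough, depending only on $d$, $s$, and $\rho$, then at every time
$$
  \cE^R\le CR^\kappa(1+\Gamma)+C\cB\qquad\mbox{for all }R\in(0,1/L]\mbox{ with }R\ge\eps,
$$
where $C$ does not depend on $R$.
\end{lemma}

\begin{proof}
We write $\mu=\mu^N$. The constant $C$ may depend on $L$, while $C_0$ does not. If $\eps>0$, we use the scales $r_j=L^j\eps$ with $j\ge0$. If $\eps=0$, we use $r_j=L^j$ with $j\in\mathbb Z$. Let $j^*$ be the first index with $r_{j^*}>R$, so that $r_{j^*}\le LR\le1$. Define
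$$
  e_j=r_j^{-s}\sum_{Q\in\cQ_{r_j},\ N\mu(Q)\ge2}\mu(Q)^2,\qquad
  \nu_j=\frac{r_j^{-s}}{N^2}\#\{k:\delta_k\le\sqrt d\,r_j\}.
$$
Only finitely many $e_j$ with $j\le j^*$ are nonzero. Summing geometric series, we find that $\sum_j\nu_j\le C\cB$.

Two particles at distance at most $r_j$ lie in equal or adjacent cubes of $\cQ_{r_j}$, and both are counted in $\nu_j$. By the Cauchy--Schwarz inequality, there are thus at most $3^dN^2r_j^s(e_j+\nu_j)$ such ordered pairs. We assign each pair to the first scale with $|X^{k\ell}|\le r_j$ and obtain
\begin{equation}\label{4.ER}
  \cE^R\le C\sum_{j\le j^*}e_j+C\cB .
\end{equation}

Let $j\le j^*$ and $r=r_j$, with $j\ge1$ if $\eps>0$. Let $M=C_0L^{d-1}$ bound the number of subcubes of side $r/L$ of a cube of side $r$ that meet a slab of width $2r/L$. We divide the cubes in the sum $e_j$ into three classes.

\emph{Thick cubes.} We distinguish whether or not $\mu(Q)\le r^{s+\kappa}$. Since $1-(s+\kappa)/d=\kappa$, estimate \eqref{4.G1} yields
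$$
  r^{-s}\sum_{Q\ \mathrm{thick}}\mu(Q)^2
  \le r^\kappa+r^{-s-(s+\kappa)/d}\sum_{Q\ \mathrm{thick}}\mu(Q)^{2+1/d}\le Cr^\kappa(1+\Gamma).
$$

\emph{Cubes with fewer than $4M$ particles.} Such a cube contains at least two particles, so each of them is counted in $\nu_j$. These cubes contribute at most $4M\nu_j$.

\emph{The remaining cubes.} Since \eqref{4.thick} fails, there are $e$ and $x'$ such that $\int_Q|(x-x')\cdot e|\,d\mu(x)<r\mu(Q)/(2L)$. By Markov's inequality, half of the mass of $Q$ lies in a slab of width $2r/L$, and hence in at most $M$ subcubes $Q'$. Those of them that contain a single particle have total mass at most $M/N\le\mu(Q)/4$. The others therefore satisfy $\sum\mu(Q')^2\ge\mu(Q)^2/(16M)$. So this class contributes at most $16ML^{-s}e_{j-1}$.

Altogether,
\begin{equation}\label{4.rec}
  e_j\le C_0L^{d-1-s}e_{j-1}+Cr_j^\kappa(1+\Gamma)+C\nu_j .
\end{equation}

If $\eps>0$, we also need a bound for $e_0$. We have $1-|\widehat\rho(\xi)|^2\le C|\xi|^{2\gamma}$ and $\|\rho_{r_1}*w\|_2\le\|\rho_{r_1}*\mu\|_2$. Therefore,
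$$
  \|w\|_2^2\le\|\rho_{r_1}*\mu\|_2^2+C\eps^{2\gamma}D .
$$
We apply \eqref{A.cubes} at the scales $\eps$ and $r_1=L\eps$. Since $d-s+2\gamma=2$, it follows that
\begin{equation}\label{4.base}
  e_0\le C_0\eps^{d-s}\|w\|_2^2\le C_0\eps^{d-s}r_1^{-d}\Big(r_1^se_1+\frac1N\Big)+C\eps^2D
  \le C_0L^{s-d}e_1+C\cB .
\end{equation}

Choose $L$ such that $C_0L^{d-1-s}\le\frac14$ and $C_0L^{s-d}\le\frac14$. We sum \eqref{4.rec} over $j$ and add \eqref{4.base} if $\eps>0$, in which case $j^*\ge1$. The terms $e_j$ on the right-hand side can be absorbed, and we obtain $\sum_{j\le j^*}e_j\le CR^\kappa(1+\Gamma)+C\cB$. In view of \eqref{4.ER}, the lemma is proved.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Limit for one species}\label{sec.one}

Both remaining theorems follow from the next criterion.

\begin{lemma}\label{lem.crit}
Let $\eps_N\to0$ or $\eps_N=0$. Suppose that for every $T$ there are numbers $\eta_N\to0$ such that, eventually,
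\begin{equation}\label{5.crit}
  \int_0^T\cB\,dt\le\eta_N(1+I_N).
\end{equation}
Then $I_N\le C$ eventually. Almost surely, every subsequence of $(\mu^N)$ has a further subsequence that converges to a finite-energy solution, with $\sigma=0$ in the case of \eqref{1.gas}.
\end{lemma}

\begin{proof}
For fixed $R\le1/L$, Lemmas \ref{lem.disp} and \ref{lem.scales} give, eventually,
$$
  I_N-TR^{-s}\le\int_0^T\cE^Rdt\le C(R^\kappa+\eta_N)(1+I_N).
$$
Choosing one sufficiently small $R$, we see that $I_N\le C$ eventually. Consequently, almost surely,
\begin{equation}\label{5.noconc}
  \limsup_{N\to\infty}\int_0^T\cE^Rdt\le CR^\kappa\qquad\mbox{for all }0<R\le1/L .
\end{equation}
We have $|\Phi^N[\phi]|\le C(\cE^R+R^{-s})$. Hence \eqref{2.ito}, \eqref{4.mom}, and \eqref{5.noconc} imply the assumptions of Lemma \ref{lem.comp}. Let $\mu$ be the limit of a convergent subsequence. For every $M>0$,
\begin{equation}\label{5.trunc}
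  \iint\min\{(|x-y|+\eps)^{-s},M\}\,d\mu^Nd\mu^N\le\cE+\frac MN .
\end{equation}
Letting $N\to\infty$ and then $M\to\infty$ shows that $\int_0^TE[\mu]dt<\infty$.

We insert into \eqref{4.Phi} a continuous cutoff with values in $[0,1]$ that vanishes for $|X^{k\ell}|\le R/2$ and equals one for $|X^{k\ell}|\ge R$. By \eqref{5.noconc}, this changes the time integral by at most $CR^\kappa$ in the limit. By Lemma \ref{lem.kernel}, the truncated integrand converges uniformly to a bounded continuous function on $\R^{2d}$. So we can let $N\to\infty$ in \eqref{2.ito}. Since the energy of $\mu$ is integrable in time, we can then let $R\to0$ by dominated convergence. This gives \eqref{1.fe} for $\phi\in\cD$, and by density for all $\phi\in C_c^\infty(\R^d)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.cut}}

We multiply the estimate of Lemma \ref{lem.jac} by $\eps^2$ and use \eqref{4.mom}. Eventually,
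$$
  \int_0^T\cB\,dt\le C\eps^2(1+I_N)+\frac{C}{N\eps^s} .
$$
This is \eqref{5.crit}, and Lemma \ref{lem.crit} applies. \qed

\subsection{Flat configurations}

We turn to \eqref{1.gas} and write $\theta=\theta_N$. The drift is $-\na U$, where
$$
  U(x)=\frac{1}{2N}\sum_{k\ne\ell}K(x^{k\ell})\quad\mbox{on}\quad
  \mathcal O=\{x\in(\R^d)^N:x^{k\ell}\ne0\mbox{ for all }k\ne\ell\}.
$$
For a unit vector $e$, define
$$
  A_k=\frac1N\sum_{\ell\ne k}|x^{k\ell}|^{-s-2},\qquad
  q_k(e)=\frac{s+2}{NA_k}\sum_{\ell\ne k}\frac{(e\cdot x^{k\ell})^2}{|x^{k\ell}|^{s+4}} .
$$
With $\pa=e\cdot\na_{x^k}$, direct differentiation gives
\begin{equation}\label{5.hess}
  \pa^2U=c_0s\,A_k\,(q_k(e)-1),\qquad|\pa q_k(e)|\le C/\delta_k .
\end{equation}
We call particle $k$ \emph{flat} if $q_k(e)\le1/4$ for some unit vector $e$. Its potential energy is then strictly concave in the direction $e$. To exploit this, we combine the Feynman--Kac formula with a bound on the Dirichlet form, a standard device in the theory of hydrodynamic limits \cite{KiLa99}.

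\begin{lemma}\label{lem.flat}
Under the assumptions of Theorem \ref{thm.gas}, eventually,
\begin{align}
  \frac1N\int_0^T\sum_{k\ \mathrm{flat}}A_k\,dt&\le\frac C\theta+CI_N+\frac{C\theta}{N}\int_0^T\sum_k\delta_k^{-2}dt,\label{5.flat}\\
  \frac{U(X(T))}{N}&\le\frac{U(X(0))}{N}+C\theta(1+I_N).\label{5.energy}
\end{align}
Moreover, $U(X(0))/N\to E[u^0]$ almost surely.
\end{lemma}

\begin{proof}
The last assertion is the strong law of large numbers for U-statistics with integrable kernel \cite[Sect.~5.4]{Ser80}.

\emph{Step 1: a Hardy inequality.} Let $dm=e^{-U/\theta}dx$ and $f\in C_c^\infty(\mathcal O)$. Fix $k$ and $e$. Put $\chi=\chi_0(q_k(e))$, where $\chi_0$ is smooth with values in $[0,1]$, equals one on $[0,\frac12]$, and vanishes on $[1,\infty)$. We expand $\int(\theta\pa f-\frac12f\chi^2\pa U)^2dm\ge0$ and integrate the mixed term by parts. Using $\chi^4\le\chi^2$ and Young's inequality, we obtain
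\begin{align*}
  \theta\int(\pa f)^2dm
  &\ge\int f^2\Big(\frac{2\chi^2-\chi^4}{4\theta}(\pa U)^2-\chi\,\pa\chi\,\pa U-\frac12\chi^2\pa^2U\Big)dm\\
  &\ge\int f^2\Big(-\frac12\chi^2\pa^2U-\theta(\pa\chi)^2\Big)dm .
\end{align*}
Let $W$ be the last bracket, averaged over the unit vectors $e$ and summed over $k$. It is continuous on $\mathcal O$, and
\begin{equation}\label{5.hardy}
  \int Wf^2dm\le\theta\int|\na f|^2dm .
\end{equation}
By \eqref{5.hess}, $-\chi^2\pa^2U\ge0$ everywhere. The function $e\mapsto q_k(e)$ has Lipschitz constant at most $2(s+2)$. So if $k$ is flat, then $q_k\le\frac12$ on a spherical cap of fixed size. It follows that
\begin{equation}\label{5.W}
  W\ge c\sum_{k\ \mathrm{flat}}A_k-C\theta\sum_k\delta_k^{-2}.
\end{equation}

\emph{Step 2: an exponential estimate.} Let $\mathcal O'$ be a smooth open set with compact closure in $\mathcal O$. With Dirichlet boundary conditions, the operator $\theta\Delta-\na U\cdot\na+W$ is self-adjoint in $L^2(\mathcal O',m)$. It is nonpositive by \eqref{5.hardy}. Its semigroup is therefore a contraction, and it is given by the Feynman--Kac formula for the process killed on leaving $\mathcal O'$. We exhaust $\mathcal O$ by such sets. Monotone convergence and Lemma \ref{lem.coll} give
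$$
  \int f(x)\,\EE_x\Big[e^{\int_0^TW(X)dt}f(X(T))\Big]dm(x)\le\int f^2dm\qquad\mbox{for all }f\ge0 .
$$
Let $F$ and $G$ be as in the proof of Lemma \ref{lem.jac}, and choose $f=\sqrt G\,e^{U/(2\theta)}$. Then $\int f^2dm=1$, so the random variable
$$
  \frac{\sqrt{G(X(0))G(X(T))}}{F(X(0))}\exp\bigg(\int_0^TW(X)\,dt+\frac{U(X(T))-U(X(0))}{2\theta}\bigg)
$$
has expectation at most one. It is thus eventually at most $e^N$. As in Lemma \ref{lem.jac}, and by \eqref{4.mom}, we conclude that, eventually,
$$
  \frac1N\int_0^TW(X)\,dt+\frac{U(X(T))-U(X(0))}{2N\theta}\le C(1+I_N).
$$
Now \eqref{5.flat} follows from \eqref{5.W}, $U\ge0$, and the bound for $U(X(0))/N$. The same argument with $W=0$ gives \eqref{5.energy}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.gas}}

We verify \eqref{5.crit}. Put $\zeta_k=1/(N\delta_k^s)$, so that $\cB=N^{-1}\sum_k\zeta_k$, and consider
$$
  P=\frac1N\int_0^T\sum_k\zeta_k^{1+1/s}dt .
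$$
This quantity is finite, since there are no collisions. We write $P=P_1+P_2$, where $P_1$ is the contribution of the particles that are not flat and $P_2$ that of the flat ones. Below, $o(1)$ denotes deterministic null sequences.

Suppose that particle $k$ is not flat. For $|x|\ge\delta_k$, we have $|e\cdot x||x|^{-s-2}\ge\delta_k(e\cdot x)^2|x|^{-s-4}$. The particles at distance larger than one contribute at most $1$ to $A_kq_k(e)/(s+2)$. Hence
$$
  \tau_k\ge\delta_k\Big(\frac{A_k}{4(s+2)}-1\Big).
$$
Since $A_k\ge N^{-1}\delta_k^{-s-2}$, this implies $N^{-1}\delta_k^{-s-1}\le C(1+\tau_k)$ if $\delta_k\le1$. The same bound is trivial if $\delta_k>1$. In other words, $\zeta_k^{1+1/s}\le CN^{-1/s}(1+\tau_k)$. By Lemma \ref{lem.disp} and $s<d$, eventually,
$$
  P_1\le CN^{1/d-1/s}(1+I_N)=o(1)(1+I_N).
$$

For the flat particles, we use $\zeta_k^{1+2/s}\le N^{-2/s}A_k$. Moreover, for all $k$, we have $N^{-2/s}\delta_k^{-2}=\zeta_k^{2/s}\le1+\zeta_k^{1+1/s}$, because $s>1$. Multiplying \eqref{5.flat} by $N^{-2/s}$ and using the assumptions on $\theta_N$, we obtain
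$$
  \frac1N\int_0^T\sum_{k\ \mathrm{flat}}\zeta_k^{1+2/s}dt
  \le\frac{C}{N^{2/s}\theta}+\frac{CI_N}{N^{2/s}}+C\theta(1+P)\le o(1)(1+I_N+P).
$$
By H\"older's inequality, $P_2\le o(1)(1+I_N+P)$.

Adding the two bounds and absorbing $P$, we find that $P\le o(1)(1+I_N)$ eventually. Another application of H\"older's inequality gives
$$
  \int_0^T\cB\,dt\le CP^{s/(s+1)}\le o(1)(1+I_N).
$$
Thus Lemma \ref{lem.crit} applies. Finally, \eqref{5.energy}, \eqref{5.trunc}, and the boundedness of $I_N$ show that $E[\mu(T)]\le E[u^0]$ for rational $T$. Since $E$ is narrowly lower semicontinuous, this extends to all times. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{appendix}
\section{Auxiliary results}

Let $\phi\in C^2(\R^d)$ have bounded first and second derivatives and satisfy
$$
  |\phi(x+z)-\phi(x)|\le C\log(1+|z|).
$$
This holds for $\phi\in C_b^2(\R^d)$ and for $\phi=\psi$. Then $(-\Delta)^\alpha\phi$ is bounded, and It\^o's formula reads
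$$
  d\phi(X_i^k)=\big(b_i^k\cdot\na\phi(X_i^k)-\sigma_i(-\Delta)^\alpha\phi(X_i^k)\big)dt+dM_i^k
$$
with martingales $M_i^k$.

\begin{lemma}[Martingale terms]\label{lem.mart}
If the processes $h^{k,N}$ are predictable and uniformly bounded, then $N^{-1}\sum_k\int_0^th^{k,N}dM_i^k\to0$ almost surely, uniformly in $t\le T$. The same is true for \eqref{1.gas}.
\end{lemma}

\begin{proof}
If $\alpha<1$, the sum consists of integrals with respect to $N_i$ independent compensated Poisson measures, with integrands bounded by $CN^{-1}\log(1+|z|)$. The second and fourth powers of $\log(1+|z|)$ are integrable with respect to $|z|^{-d-2\alpha}dz$. By Kunita's inequality \cite[Theorem 4.4.23]{App09}, the fourth moment of the supremum is at most $C(N^{-2}+N^{-3})$. If $\alpha=1$, the Burkholder--Davis--Gundy inequality gives the bound $CN^{-2}$. Both bounds are summable in $N$.
\end{proof}

\begin{lemma}[Compactness]\label{lem.comp}
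Let $\mu^N(t)$ be nonnegative measures. Assume that, for all $T$ and $\phi\in\cD$,
$$
  \limsup_{N\to\infty}\sup_{t\le T}\langle\mu^N(t),\psi\rangle<\infty,\qquad
  \lim_{h\to0}\limsup_{N\to\infty}\sup_{\substack{t,t'\le T\\|t-t'|\le h}}|\langle\mu^N(t)-\mu^N(t'),\phi\rangle|=0 .
$$
Then a subsequence converges to a narrowly continuous curve with locally bounded $\psi$-moment.
\end{lemma}

\begin{proof}
By Prokhorov's theorem, a subsequence converges narrowly at all rational times. By the second assumption, $\langle\mu^N,\phi\rangle$ then converges locally uniformly to a continuous function for every $\phi\in\cD$. Uniform tightness and the density of $\cD$ extend this to $\phi\in C_b(\R^d)$. The moment bound is preserved by lower semicontinuity.
\end{proof}

\begin{lemma}[Convex functions of semimartingales]\label{lem.conv}
Let $\cF$ be a convex Lipschitz function on a Euclidean space. There is a Borel map $p$ with $p(z)\in\pa\cF(z)$ such that every semimartingale $Z$ satisfies
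$$
  \cF(Z(T))-\cF(Z(0))\ge\int_0^Tp(Z(t-))\cdot dZ(t).
$$
\end{lemma}

\begin{proof}
Let $\cF_\eta(z)=\int\cF(z+\eta w)\varphi(w)dw$, where $\varphi$ is a smooth probability density with compact support. The inequality holds for $\cF_\eta$ and $\na\cF_\eta$, because the second-order and jump corrections in It\^o's formula are nonnegative. The gradients
$$
  \na\cF_\eta(z)=-\int\frac{\cF(z+\eta w)-\cF(z)}{\eta}\na\varphi(w)\,dw
$$
are uniformly bounded. They converge for every $z$ as $\eta\to0$, since $\cF$ has one-sided directional derivatives. Their limit $p(z)$ is a subgradient. We conclude by dominated convergence for stochastic integrals.
\end{proof}

\begin{lemma}[Kernel estimates]\label{lem.kernel}
Let $\beta<1$. Then \eqref{4.J} holds, and $|\na K_\eps(x)-\na K(x)|\le C\eps|x|^{-s-2}$ for $|x|\ge\eps>0$. Furthermore, for every finite measure $\mu\ge0$ and every $r>0$,
\begin{equation}\label{A.cubes}
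  c\,r^{-d}\sum_{Q\in\cQ_r}\mu(Q)^2\le\|\rho_r*\mu\|_2^2\le Cr^{-d}\sum_{Q\in\cQ_r}\mu(Q)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{4.J} is clear for $\eps=0$. By scaling, we may otherwise take $\eps=r=1$. The function $V=\rho*\rho$ is a radial, radially nonincreasing Schwartz function. We split $K$ into a compactly supported integrable part and a smooth part whose Hessian is bounded by $C(1+|x|)^{-s-2}$. This shows that $\na K_1=\na K+O(|x|^{-s-2})$ for $|x|\ge1$, which is the second claim and gives \eqref{4.J} for large $|x|$.

The function $J_1$ is continuous, and $J_1(0)=\|\Lambda^\gamma\rho\|_2^2/d>0$. Let $y^*$ be the reflection of $y$ in $\{y_1=0\}$. For $x=(a,0,\ldots,0)$ with $a>0$,
$$
  \pa_1K_1(x)=\int_{\{y_1>0\}}\pa_1V(y)\big(K(x-y)-K(x-y^*)\big)dy<0 .
$$
So $J_1$ is positive everywhere, and \eqref{4.J} follows.

For \eqref{A.cubes}, we write $\|\rho*\mu\|_2^2=\iint V(x-y)d\mu d\mu$. The upper bound follows from the decay of $V$ and $2\mu(Q)\mu(Q')\le\mu(Q)^2+\mu(Q')^2$. For the lower bound, we divide each cube into a fixed number of subcubes on which $V(x-y)\ge c$ and apply the Cauchy--Schwarz inequality.
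\end{proof}

\begin{lemma}[Absence of collisions]\label{lem.coll}
For distinct initial positions, \eqref{1.gas} has a unique global solution, and it stays in $\mathcal O$ almost surely.
\end{lemma}

\begin{proof}
Let $\delta=|x^{k\ell}|$ be the smallest distance in a configuration, and let $e=x^{k\ell}/\delta$. We sum $e\cdot b^j$ over all $j$ with $e\cdot x^j\ge e\cdot x^k$. The forces within this group cancel. All other terms are nonnegative, and one of them equals $c_0s\,\delta^{-s-1}/N$. Hence $|\na U|\ge c(N)\delta^{-s-1}$, while $\Delta U\le C(N)\delta^{-s-2}$. It follows that $\theta\Delta U-|\na U|^2\le C(N)$ on $\mathcal O$.

The drift is bounded and locally Lipschitz continuous on $\{U\le M\}$, so the solution exists until $U$ reaches the level $M$. By It\^o's formula, this happens before time $T$ with probability at most $(U(X(0))+C(N)T)/M$. We let $M\to\infty$.
\end{proof}
\end{appendix}

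%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
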